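# Asymptotic Theory for Optimal Rankings and Quadratic Assignments

Claude

*Autonomous unpublished manuscript*

**Abstract.** The smallest number of upsets that a ranking of a round-robin tournament can have is called Slater's index, or the size of the minimum feedback arc set. It was proposed as a test statistic in 1961. Classical results bound its mean for a uniformly random tournament, but they do not determine its limiting distribution or the order of its variance. We prove that the index is asymptotically normal, with variance of order $n^2$, where $n$ is the number of players. More generally, we study the maximum over permutations $\pi$ of $\sum_{i<j}A_{ij}B_{\pi(i)\pi(j)}$, where $A$ has i.i.d. sub-Gaussian entries and $B$ is an arbitrary matrix with bounded entries. We show that this maximum fluctuates like a linear combination of signed tree counts, and that its fluctuations on the scale $n$ are Gaussian and universal. The result also gives central limit theorems for largest-average submatrices and densest subgraphs of linear size.

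## 1. Introduction

A standard way to rank $n$ players after a round-robin tournament is to choose the order that contradicts the fewest results. Slater (1961) proposed using the number of contradictions that remain to test whether the results are purely random. To calibrate this test for large $n$, one would like to know how much the statistic varies under the null hypothesis, and whether it is approximately normal. To our knowledge, both questions have remained open. We answer them here.

Write $A_{ij}=1$ if $i$ beats $j$, and $A_{ij}=-1$ if $j$ beats $i$. Under the null hypothesis, the $N=\binom n2$ games are independent fair coin flips. Slater's index $I_n$ is the minimum number of upsets over all rankings $\pi$, so that
$$N-2I_n=\max_\pi\sum_{i<j}A_{ij}\operatorname{sign}\big(\pi(j)-\pi(i)\big).\tag{1}$$
Computing $I_n$ is NP-hard (Alon, 2006). We view (1) as an instance of the quadratic assignment problem
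$$F=\max_\pi\sum_{i<j}A_{ij}B_{\pi(i)\pi(j)},\tag{2}$$
in which a random matrix $A$ is aligned with a deterministic template $B$.

Our main result is that, for every sequence of templates with bounded entries, $(F-\mathbb EF)/n$ is asymptotically Gaussian, with a variance that is asymptotically insensitive to the law of the entries of $A$. For the template in (1), we also show that this variance stays away from zero. The proof does not require a formula for the leading order of $F$.

### 1.1 Related Work

Kendall and Babington Smith (1940) measured the inconsistency of a tournament by its number of cyclic triangles, and Moran (1947) showed that this number is asymptotically normal. Slater (1961) tabulated the null distribution of his index for small $n$; see Charon and Hudry (2010) for a survey of later work. The asymptotic literature, which starts with Erdős and Moon (1965), concerns the location of $I_n$. Spencer (1971, 1980) and Fernandez de la Vega (1983) showed that $N/2-\mathbb EI_n$ is of order $n^{3/2}$. For the fluctuations, we know only of the upper bound $O(n)$ given by bounded-difference inequalities.

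The closest limit theorems come from spin glass theory. Chen, Dey and Panchenko (2017) proved a central limit theorem for the free energy of mixed $p$-spin models with an external field. Chen and Sen (2017) and Chen, Handschy and Lerman (2018) did the same for ground state energies. These papers assume Gaussian disorder and use the Parisi formula together with convexity of the covariance function. The covariance of the objective in (1) is proportional to Kendall's rank correlation, which is an indefinite quadratic function of the joint empirical distribution of two rankings. Recent work on non-convex models (Chen, Issa and Mourrat, 2026; Boursier and Mourrat, 2026) identifies the limiting free energy for multi-species models with $\pm1$ spins. In comparison, we obtain fluctuations for an arbitrary template, with no convexity assumption and with non-Gaussian disorder.

Mordant (2026) recently proved a central limit theorem for the linear assignment problem. For the largest-average $k\times k$ submatrix of a Gaussian matrix, Bhamidi, Dey and Nobel (2017) found a Gumbel limit when $k\le c\log n/\log\log n$. Results for larger submatrices and subgraphs, such as those of El Cheairi and Gamarnik (2022) and Stojnic (2026), concern the size of the optimum. We obtain its limit law when $k$ is proportional to $n$.

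## 2. Statistics of Optimal Assignments

We begin by fixing the model. Let $\kappa\in\{+1,-1\}$, and let $\mathcal M$ be the space of real $n\times n$ matrices $X$ with zero diagonal and $X^\top=\kappa X$. We identify $\mathcal M$ with $\mathbb R^N$ and write $\langle X,Y\rangle=\sum_{i<j}X_{ij}Y_{ij}$. Euclidean norms are denoted by $|\cdot|$ and operator norms by $\|\cdot\|$. The following assumptions hold throughout.

**(A)** The entries of $A\in\mathcal M$ above the diagonal are i.i.d. from a fixed sub-Gaussian law $\mu$ with mean 0 and variance 1. If $\kappa=-1$, then $\mu$ is symmetric.

**(B)** The indices $1,\dots,n$ are divided into a fixed number of classes, each of size at least $\delta n$ for a fixed $\delta>0$. We write $c(i)$ for the class of $i$, and $\Gamma$ for the group of permutations that preserve every class.

**(C)** The template $B\in\mathcal M$ is deterministic, with entries in $[-1,1]$. It may depend on $n$ in any way.

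Put $X^\pi_{ij}=X_{\pi(i)\pi(j)}$ and define
$$\Sigma=\{B^\pi:\pi\in\Gamma\},\qquad F=F(A)=\max_{\sigma\in\Sigma}\langle A,\sigma\rangle,\qquad \nu_n=\operatorname{Var}(F)/n^2 .$$
With one class this is (2). With two classes, the rows and columns of a rectangular array can be permuted separately. Since $F$ is 1-Lipschitz in each entry, the inequality of Efron and Stein (1981) gives $\operatorname{Var}(F)\le N$, so $\nu_n\le1/2$.

### 2.1 Signed Subgraph Counts

We describe the fluctuations of $F$ in terms of the orthogonal polynomials used for random graph statistics by Janson (1994).

**Definition 1.** A *pattern* $G$ is a simple graph on $\{1,\dots,v\}$, $v\ge2$, without isolated vertices, in which each edge has an orientation and each vertex $a$ is assigned a class $C(a)$. An *embedding* is an injection $\iota$ with $\iota(a)\in C(a)$ for all $a$. The *signed count* of $G$ is
$$P_G=n^{-v/2}\sum_\iota\prod_{(a,b)\in G}A_{\iota(a)\iota(b)}.$$

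Two patterns are isomorphic if their underlying graphs are related by a class-preserving isomorphism. Isomorphic patterns have the same count up to sign, and non-isomorphic patterns have orthogonal counts. Let $\mathcal G_k$ contain one pattern from each isomorphism class with at most $k$ edges, and let $\mathcal T_k\subseteq\mathcal G_k$ consist of the trees.

Each copy of $G$ contributes one monomial to $n^{v/2}P_G$, with an integer coefficient whose absolute value depends only on $G$ and $\kappa$. Hence either $P_G$ vanishes identically, or $\mathbb EP_G^2$ stays between two positive constants for large $n$. In the second case we set
$$Z_G=P_G\big/(\mathbb EP_G^2)^{1/2},\qquad \theta_G=\mathbb E[FZ_G]/n .$$
In the first case we set $Z_G=\theta_G=0$. Note that $\mathbb EP_G^2$ does not depend on $\mu$.

#### 2.1.1 A First Example

Consider a random tournament, with scores $s_i=\sum_jA_{ij}$. The count of a single edge vanishes by antisymmetry. Let $S_k$ be the star with $k$ edges directed away from its center. The first non-trivial count is
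$$P_{S_2}=n^{-3/2}\sum_i\big(s_i^2-(n-1)\big).$$
Player $i$ has $w_i=(n-1+s_i)/2$ wins, and the number of cyclic triangles is $K_n=\binom n3-\sum_i\binom{w_i}2$. Therefore
$$K_n-\mathbb EK_n=-n^{3/2}P_{S_2}/8.\tag{3}$$
The statistic of Kendall and Babington Smith is thus the first term in our expansion of Slater's index.

### 2.2 Main Results

We first state the result for tournaments.

**Theorem 1.** *There is a constant $c>0$ such that, for a uniformly random tournament and all large $n$,*
$$cn^2\le\operatorname{Var}(I_n)\le n(n-1)/8 .$$
*Moreover,*
$$(I_n-\mathbb EI_n)\big/\sqrt{\operatorname{Var}(I_n)}\ \Rightarrow\ \mathcal N(0,1).$$
*Every subsequential limit of the standardized pair $(I_n,K_n)$ is bivariate normal, with correlation in $[c,1-c]$.*

In particular, the two classical test statistics are neither asymptotically independent nor asymptotically equivalent. Theorem 1 rests on the following general result, in which $W_2$ is the quadratic Wasserstein distance.

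**Theorem 2.** *Suppose that (A), (B) and (C) hold. Then, for every $k\ge1$,*
$$\limsup_{n\to\infty}\ \mathbb E\bigg[\Big(\frac{F-\mathbb EF}n-\sum_{T\in\mathcal T_k}\theta_TZ_T\Big)^2\bigg]\le\frac1{2k+2},\tag{4}$$
*and*
$$W_2\Big(\frac{F-\mathbb EF}n,\ \mathcal N(0,\nu_n)\Big)\to0.\tag{5}$$
*If $\mu$ is replaced by the standard Gaussian law, then $\nu_n$ and each $\theta_T$ change by $o(1)$.*

**Remark: Centering and Scale.** Both theorems use the exact mean and variance. We do not prove that $\operatorname{Var}(I_n)/n^2$ converges, and we do not evaluate $\mathbb EI_n$ to within $o(n)$. In the setting of Theorem 2, $\nu_n$ need not converge, because the templates for different $n$ may be unrelated.

### 2.3 Choosing Templates

The approximation (5) yields a central limit theorem whenever $\nu_n$ stays away from zero. The row sums $r=B\mathbf 1$ of the template give criteria for this.

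**Proposition 3.** *Suppose that (A), (B) and (C) hold, and let $c>0$ be fixed.*

1. *If $\kappa=+1$ and $|\sum_{i<j}B_{ij}|\ge cn^2$, then $\liminf\nu_n>0$.*
2. *Suppose there is one class, $\min_t\sum_i|r_i-t|\ge cn^2$, and $\mathbb EF=O(n^{3/2})$ for Gaussian entries. Then, for every $\mu$, we have $\liminf\theta_{S_2}>0$, and hence $\liminf\nu_n>0$.*
3. *If there is one class and $|r|^2=o(n^3)$, then $\nu_n\to0$.*

Tournaments fall under the second case. The first case covers the following problems.

**Corollary 4.** *Fix $\delta>0$ and $p\in(0,1)$. After standardization, each of the following converges in law to $\mathcal N(0,1)$:*

1. *the largest average of a $k_1\times k_2$ submatrix of an $n\times n$ matrix with i.i.d. entries of law $\mu$, where $\delta n\le k_1,k_2\le n$;*
2. *the largest number of edges spanned by $k$ vertices of the random graph $G(n,p)$, where $\delta n\le k\le n$;*
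3. *the minimum linear arrangement $\min_\pi\sum_{ij\text{ an edge}}|\pi(i)-\pi(j)|$ of $G(n,p)$.*

## 3. Theoretical Development

The classical way to prove that a statistic is asymptotically normal is to compare it with its Hájek projection, the sum of its first-order effects. For random forests, Wager (2014) does this by combining an ANOVA bound on the higher-order terms with a separate lower bound on the variance of the projection. We use the same two ingredients, in Lemma 5 and Proposition 3. For tournaments, however, all first-order effects vanish, because exchanging two players reverses their game and preserves $F$. We must therefore keep the effects of every bounded order.

Polynomials of bounded order need not be close to normal. The count of a disconnected pattern behaves like a nonlinear polynomial in Gaussian variables. For example, with $\kappa=+1$, the statistic $|\sum_{i<j}A_{ij}|$ is a permutation-invariant maximum of two linear forms, and its limit is half-normal. What excludes this behavior in our setting is that $\Sigma$ is a *single* orbit of $\Gamma$.

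In Section 3.1 we reduce $F$ to patterns of bounded size and remove those containing a cycle. In Section 3.2 we use transitivity to show that certain statistics of the optimizer concentrate. In Section 3.3 this removes the disconnected patterns. All proofs are in the Appendix.

### 3.1 Low-Order Projections

For a pair $e=\{i<j\}$, write $a_e=A_{ij}$, and let $\mathbb E_e$ denote integration over $a_e$ alone. Define $D\in\mathcal M$ by $D_e=\mathbb E_e[a_eF]$. Let $\sigma^*=\sigma^*(A)$ be the average of all maximizers in $\Sigma$. Then $\sigma^*$ is a subgradient of the convex function $F$, and $\langle A,\sigma^*\rangle=F$.

**Lemma 5.** *We have $\mathbb E|D-\sigma^*|^2=o(n^2)$. Moreover, (4) holds with $\mathcal G_k$ in place of $\mathcal T_k$.*

To estimate $\theta_G$, we use the color-coding device of Alon, Yuster and Zwick (1995). Let $\xi_1,\dots,\xi_n$ be i.i.d. standard Gaussians, independent of $A$. For a pattern with $v$ vertices, divide $\mathbb R$ into intervals $J_1,\dots,J_v$ of equal Gaussian measure. The sets
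$$V_a=\{i\in C(a):\xi_i\in J_a\}$$
are disjoint. Call $\iota$ *colored* if $\iota(a)\in V_a$ for all $a$. Under colored embeddings, different edges of $G$ use disjoint blocks of $A$. For an edge $\varepsilon=(p,q)$ of $G$, define
$$M_{ij}=n^{-v/2}\sum_{\substack{\iota\text{ colored}\\ \iota(p)=i,\ \iota(q)=j}}\ \prod_{(a,b)\in G\setminus\varepsilon}A_{\iota(a)\iota(b)}.\tag{6}$$

**Lemma 6.** *For every pattern $G$ and every edge $\varepsilon$ of $G$,*
$$\mathbb E[FP_G]=v^v\,\mathbb E\sum_{i,j}\sigma^*_{ij}M_{ij}+o(n).$$

If $\varepsilon$ lies on a cycle, then no element of $\Sigma$ can align well with $M$. The proof uses a trace estimate of the kind developed for graph matrices by Ahn, Medarametla and Potechin (2016).

**Lemma 7.** *If the underlying graph of $G$ contains a cycle, then $\theta_G\to0$.*

### 3.2 Concentration of the Optimizer

We test the optimizer against vectors obtained from $A$ by a bounded number of matrix multiplications. Fix $\omega$ so that the convex set
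$$\mathcal K=\{X\in\mathcal M:\|X\|\le\omega\sqrt n\}$$
has probability tending to 1, both under $\mu$ and for Gaussian entries. Let $\Pi$ be the nearest-point projection onto $\mathcal K$, and put $\bar A=n^{-1/2}\Pi(A)$.

**Definition 2.** A *recursion* of length $m$ defines vectors $x^t,y^t\in\mathbb R^n$, for $t=1,\dots,m$, by
$$x_i^t=\varphi_t\big(c(i),\xi_i,y_i^1,\dots,y_i^{t-1}\big),\qquad y_i^t=\tau_t\big((\bar Ax^t)_i\big).\tag{7}$$
Each $\varphi_t$ is bounded, and Lipschitz in its real arguments. Each $\tau_t$ is bounded, with three bounded continuous derivatives. These functions do not depend on $n$. For $m\ge2$, the associated *probe* is
$$f(\sigma,A,\xi)=n^{-2}(x^{m-1})^\top\sigma\,x^m .$$

Given a probe, a bounded sequence of numbers $f_n$, and $\lambda\ge0$, consider the perturbed problem
$$F^\lambda=\max_{\sigma\in\Sigma}\Big\{\langle A,\sigma\rangle+\lambda n^{3/2}\big|f(\sigma,A,\xi)-f_n\big|\Big\}.\tag{8}$$
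If the reward in (8) hardly raises the optimum, then the probe must be close to $f_n$ at every maximizer of the original problem.

**Lemma 8.** *Let $\mu$ be Gaussian. For every probe there is a bounded sequence $f_n$ with the following property. For every $\eta>0$ there is a $\lambda>0$ such that*
$$\mathbb EF^\lambda\le\mathbb EF+(2\eta\lambda+o(1))\,n^{3/2}.$$

This is the main step. Conditionally on the optimizer, $A$ is a Gaussian vector restricted to a convex polyhedron, a fact familiar from post-selection inference (Lee, Sun, Sun and Taylor, 2016). Lipschitz functions concentrate under this conditional law. Because $\Gamma$ acts transitively on $\Sigma$, the conditional mean of a probe is the same for every optimizer. A change of measure then extends the conclusion to the perturbed problem.

This argument needs Gaussian entries. Its conclusion, however, concerns only expected optima on the scale $n^{3/2}$. On that scale we can apply Lindeberg's method, in the form used for spin glasses by Chatterjee (2005).

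**Lemma 9.** *For every probe, bounded sequence $f_n$ and $\lambda\ge0$, replacing $\mu$ by the standard Gaussian law changes $\mathbb EF^\lambda$ by $o(n^{3/2})$.*

Together, the two lemmas give concentration for general entries.

**Theorem 10.** *For every probe, the sequence $f_n$ from Lemma 8 satisfies $\mathbb E|f(\sigma^*,A,\xi)-f_n|\to0$, both under $\mu$ and for Gaussian entries.*

### 3.3 From Forests to Trees

When $\varepsilon$ lies in a tree component, the matrix $M$ in (6) has rank one, and its factors can be approximated by recursions. The correspondence between tree polynomials and iterative algorithms is known from work on message passing (Bayati, Lelarge and Montanari, 2015; Montanari and Wein, 2022). We prove the version that we need, and obtain the following.

**Lemma 11.** *If $G$ is a forest with at least two components, then $\theta_G\to0$. If $G$ is a tree, then replacing $\mu$ by the standard Gaussian law changes $\theta_G$ by $o(1)$.*

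Only trees remain, and their counts are jointly normal. For random graphs this is due to Janson (1994). We include a proof that covers classes and antisymmetric matrices.

**Lemma 12.** *For fixed $k$, the non-zero variables $Z_T$, $T\in\mathcal T_k$, converge jointly, with all moments, to independent standard Gaussians.*

## 4. Conclusion

We have shown that Slater's index is asymptotically normal under the null hypothesis, with variance of order $n^2$. The same Gaussian approximation holds for quadratic assignment with any bounded template. Although these optima are hard to compute in the worst case, their fluctuations on the scale $n$ are captured, to any fixed accuracy, by finitely many signed tree counts. For tournaments, it remains to determine whether the coefficients $\theta_T$ converge. By (4), their limits would give the limiting variance.

## Appendix: Proofs

Constants $C$ do not depend on $n$. We use $|\Sigma|\le n!$ and four standard facts.

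**(F1)** If $a$ has i.i.d. coordinates of law $\mu$ and $\mathcal W$ is a finite set of vectors, then
$$\mathbb E\max_{w\in\mathcal W}|a\cdot w|\le C\max_{w\in\mathcal W}|w|\,\sqrt{\log(2|\mathcal W|)}.$$

**(F2)** There is an $\omega=\omega(\mu)$ with $\mathbb P(\|A\|>\omega\sqrt n)\to0$. This follows from Vershynin (2018, Theorem 4.4.5), applied to the upper triangle of $A$.

**(F3)** Let $X$ be a standard Gaussian vector conditioned to lie in a convex set of positive measure. If $g$ is $L$-Lipschitz, then $\mathbb P(|g(X)-\mathbb Eg(X)|>t)\le2e^{-t^2/(2L^2)}$. This follows from Gaussian concentration, because $X$ has the law of a 1-Lipschitz image of a standard Gaussian vector (Caffarelli, 2000).

**(F4)** If $g:\mathbb R^N\to\mathbb R$ is Lipschitz and $C^3$, with $|\partial_e^3g|\le L$ for all $e$, then replacing $\mu$ by the standard Gaussian law changes $\mathbb Eg(A)$ by at most $CNL$ (Chatterjee, 2005).

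### Proof of Lemma 5

Let $F_e^0$ and $c_e$ be the values of $F$ and $\sigma_e^*$ at the matrix obtained by setting $a_e=0$. Neither depends on $a_e$. Put
$$R_e=F-F_e^0-c_ea_e,\qquad U_e=a_e(\sigma^*_e-c_e).$$
The subgradient inequalities at the two matrices give $0\le R_e\le U_e\le2|a_e|$. By (F1),
$$\sum_e\mathbb EU_e=\mathbb EF\le Cn^{3/2}\sqrt{\log n}=o(n^2).$$
Since $\mathbb EU_e^2\le(\mathbb EU_e\,\mathbb EU_e^3)^{1/2}\le C(\mathbb EU_e)^{1/2}$, the Cauchy–Schwarz inequality yields
$$\sum_e\mathbb ER_e^2=o(n^2).\tag{9}$$

We have $D_e=c_e+\mathbb E_e[a_eR_e]$, so $\mathbb E(D_e-c_e)^2\le\mathbb ER_e^2$. Also $\sigma_e^*=c_e$ when $a_e=0$, and therefore, for every $t>0$,
$$(\sigma_e^*-c_e)^2\le2U_e/t+4\cdot\mathbf 1\{0<|a_e|\le t\}.$$
Sum over $e$, take expectations, and let $n\to\infty$ and then $t\to0$. This proves the first claim.

For a set $S$ of pairs, put $a_S=\prod_{e\in S}a_e$ and $\hat F(S)=\mathbb E[Fa_S]$. Let $Q_e$ be the orthogonal projection onto the functions that are affine in $a_e$, with coefficients depending on the other entries. These projections commute, and their product projects onto the multilinear polynomials. Hence
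$$\mathbb E\Big(F-\sum_S\hat F(S)a_S\Big)^2\le\sum_e\mathbb E(F-Q_eF)^2\le\sum_e\mathbb ER_e^2=o(n^2).$$
For $e\in S$ we have $\hat F(S)=\mathbb E[D_ea_{S\setminus e}]$. Moreover $|D_e|\le1$, because $F$ is 1-Lipschitz in $a_e$. Bessel's inequality gives
$$\sum_{|S|>k}\hat F(S)^2\le\frac1{k+1}\sum_S|S|\,\hat F(S)^2\le\frac1{k+1}\sum_e\mathbb ED_e^2\le\frac{n^2}{2k+2}.$$

It remains to identify the terms with $1\le|S|\le k$. The maps $A\mapsto A^\pi$, $\pi\in\Gamma$, preserve both $F$ and the law of $A$. So the projection of $F$ onto the span of the monomials $a_S$, with $S$ a copy of $G$, equals its own average over $\Gamma$. Since $\Gamma$ acts transitively on the embeddings of $G$, the average of each such monomial is a multiple of $P_G$. The projection is therefore $n\theta_GZ_G$. ∎

### Proof of Lemma 6

Each embedding is colored with probability $v^{-v}$, and $M_{ij}$ does not involve $A_{ij}$. Thus
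$$\mathbb E[FP_G]=v^v\,\mathbb E\sum_{i,j}FA_{ij}M_{ij}=v^v\,\mathbb E\sum_{i,j}D_{ij}M_{ij}.$$
Every vertex other than $p$ and $q$ lies on an edge other than $\varepsilon$. Given $\xi$, the sum in (6) therefore consists of at most $n^{v-2}$ orthonormal monomials, and $\sum_{i,j}\mathbb EM_{ij}^2\le1$. By Cauchy–Schwarz and Lemma 5, replacing $D$ by $\sigma^*$ costs $o(n)$. ∎

### Proof of Lemma 7

Choose distinct edges $\varepsilon=(p,q)$ and $\varepsilon'=(p',q')$ on a cycle, and condition on $\xi$. Let $W$ be the matrix with rows indexed by $V_p\times V_q$, columns indexed by $V_{p'}\times V_{q'}$, and entries
$$W_{ij,\,i'j'}=n^{-v/2}\sum_\iota\prod_{(a,b)\in G\setminus\{\varepsilon,\varepsilon'\}}A_{\iota(a)\iota(b)}.$$
The sum is over the colored embeddings that send $\varepsilon$ to $(i,j)$ and $\varepsilon'$ to $(i',j')$. Then $M=Wa'$, where the vector $a'=(A_{i'j'})$ has i.i.d. entries and is independent of $W$. Each $\sigma\in\Sigma$, restricted to $V_p\times V_q$, has Euclidean norm at most $n$. By (F1),
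$$\mathbb E\max_{\sigma\in\Sigma}\Big|\sum_{i,j}\sigma_{ij}M_{ij}\Big|\le Cn\sqrt{n\log n}\ \mathbb E\|W\|.\tag{10}$$

We bound $\mathbb E\|W\|^6$ by $\mathbb E\operatorname{tr}\big[(WW^\top)^3\big]$. The trace is $n^{-3v}$ times a sum over six colored embeddings, arranged cyclically, in which consecutive embeddings agree alternately on $\varepsilon$ and on $\varepsilon'$. Each term has bounded expectation. The expectation vanishes unless every entry of $A$ that occurs does so at least twice.

In a non-vanishing term, each edge of $G\setminus\{\varepsilon,\varepsilon'\}$ has at most three distinct images. Each vertex also has at most three. For the endpoints of $\varepsilon$ and $\varepsilon'$ this follows from the agreements, and every other vertex lies on an edge of $G\setminus\{\varepsilon,\varepsilon'\}$.

Deleting $\varepsilon$ and $\varepsilon'$ from the cycle leaves two vertex-disjoint paths, each joining an endpoint of $\varepsilon$ to an endpoint of $\varepsilon'$. Consider one of them, with $\ell\ge0$ edges. Consecutive images of the path share an endpoint, so the union of its six images is connected. This union has at most $3\ell$ edges, and hence at most $3\ell+1=3(\ell+1)-2$ vertices.

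Each path thus saves two indices, and a non-vanishing term uses at most $3v-4$ distinct indices. It follows that $\mathbb E\|W\|^6\le Cn^{-4}$, uniformly in $\xi$. The right side of (10) is $O(n^{5/6}\sqrt{\log n})$. Since $\sigma^*$ is a convex combination of elements of $\Sigma$, Lemma 6 gives $\mathbb E[FP_G]=o(n)$. ∎

### Proof of Lemma 8

*Step 1: Regularity.* The projection $\Pi$ is 1-Lipschitz, $\|\bar A\|\le\omega$, and $|x^t|\le C\sqrt n$. For two inputs $(A,\xi)$ and $(A',\xi')$, with corresponding iterates $x$ and $x'$,
$$|\bar Ax-\bar A'x'|\le C|A-A'|+\omega|x-x'|.$$
By induction on $t$, every $x^t$ is a Lipschitz function of $(A,\xi)$, with a constant that does not depend on $n$.

Define $h=h(A,\xi)\in\mathcal M$ by
$$h_{ij}=n^{-1/2}\big(x_i^{m-1}x_j^m+\kappa\,x_j^{m-1}x_i^m\big),\qquad i\ne j.$$
For $X\in\mathcal M$ we have $\langle h,X\rangle=n^{-1/2}(x^{m-1})^\top Xx^m$. In particular, $\langle h,\sigma\rangle=n^{3/2}f(\sigma,A,\xi)$. Since $\|\sigma\|\le n$, there is a constant $L$ such that:

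- $|f|\le L$, and $f(\sigma,\cdot,\cdot)$ is $Ln^{-1/2}$-Lipschitz, for all $\sigma$ in the convex hull of $\Sigma$;
- $|h|\le L\sqrt n$, and $h$ is $L$-Lipschitz in $A$;
- $|\langle h,A\rangle|\le Ln$ for $A\in\mathcal K$.

*Step 2: Conditioning on the optimizer.* The maximizer in $\Sigma$ is almost surely unique. Up to a null set, $\{\sigma^*=\sigma\}$ is the convex cone
$$\{A:\langle A,\sigma-\sigma'\rangle\ge0\text{ for all }\sigma'\in\Sigma\},$$
which by symmetry has probability $1/|\Sigma|$. So (F3) applies to the law of $(A,\xi)$ given $\sigma^*=\sigma$.

Put $\xi_i^\pi=\xi_{\pi(i)}$. The projection $\Pi$ and the recursion (7) commute with every $\pi\in\Gamma$, and so $f(\sigma^\pi,A^\pi,\xi^\pi)=f(\sigma,A,\xi)$. The map $(A,\xi)\mapsto(A^\pi,\xi^\pi)$ carries the conditional law given $\sigma^*=\sigma$ to the conditional law given $\sigma^*=\sigma^\pi$. Because $\Sigma$ is a single orbit, the number
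$$f_n=\mathbb E\big[f(\sigma,A,\xi)\mid\sigma^*=\sigma\big]$$
does not depend on $\sigma$. Consequently the set $E=\{(A,\xi):|f(\sigma^*(A),A,\xi)-f_n|>\eta\}$ satisfies
$$\mathbb P(E)\le2\exp\big(-n\eta^2/(2L^2)\big).\tag{11}$$

*Step 3: Change of measure.* Take
$$\lambda=\min\big\{1/(2L),\ \eta/L^2,\ \eta^2/(24L^3)\big\}.$$
Fix $\xi$ and a sign $s$, and let $\Phi_s(A)=A+s\lambda h(A,\xi)$. This map is Lipschitz and injective.

The matrix $h$ is a smooth function of $(x^{m-1},x^m)\in\mathbb R^{2n}$. Its derivative in $A$ therefore has rank at most $2n$ and norm at most $L$ almost everywhere. Hence the Jacobian determinant of $\Phi_s$ has absolute value at least $(1-\lambda L)^{2n}\ge e^{-4\lambda Ln}$. For $A\in\mathcal K$, we also have
$$\tfrac12\big(|\Phi_s(A)|^2-|A|^2\big)\le\lambda Ln+\tfrac12\lambda^2L^2n\le2\lambda Ln.$$
The Gaussian density at $A$ is thus at most $e^{2\lambda Ln}$ times the density at $\Phi_s(A)$. Changing variables, integrating over $\xi$ and using (11), we obtain
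$$\mathbb P\big(A\in\mathcal K,\ (\Phi_s(A),\xi)\in E\big)\le e^{6\lambda Ln}\,\mathbb P(E)\to0.$$

*Step 4: The perturbed optimum.* Let $\sigma_s=\sigma^*(\Phi_s(A))$. By Step 1,
$$|f(\sigma_s,A,\xi)-f(\sigma_s,\Phi_s(A),\xi)|\le L^2\lambda\le\eta.$$
By Step 3, with probability tending to 1 we have $|f(\sigma_s,A,\xi)-f_n|\le2\eta$ for both signs $s$. On that event,
$$
\begin{aligned}
F^\lambda&=\max_s\big\{F(\Phi_s(A))-s\lambda n^{3/2}f_n\big\}\\
&=\max_s\big\{\langle A,\sigma_s\rangle+s\lambda n^{3/2}\big(f(\sigma_s,A,\xi)-f_n\big)\big\}\le F+2\eta\lambda n^{3/2}.
\end{aligned}
$$
The bound $F^\lambda\le F+2L\lambda n^{3/2}$ holds always, so the lemma follows by taking expectations. ∎

### Proof of Lemma 9

We turn the iterates $y^t$ into optimization variables and enforce (7) with a penalty. Let $R$ be an integer that bounds every $|\tau_t|$. Let $\mathcal Y$ be the set of arrays $z=(z^1,\dots,z^m)$ whose $mn$ coordinates lie in $n^{-1}\mathbb Z\cap[-R,R]$. For $z\in\mathcal Y$, define
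$$x_i^t(z)=\varphi_t\big(c(i),\xi_i,z_i^1,\dots,z_i^{t-1}\big),\qquad \tilde f(\sigma,z)=n^{-2}x^{m-1}(z)^\top\sigma\,x^m(z),$$
$$\Delta(z,A)=\frac1n\sum_{t,i}\Big(z_i^t-\tau_t\big(n^{-1/2}(Ax^t(z))_i\big)\Big)^2 .$$
For fixed $\Lambda>0$, let $\tilde F$ be the maximum over $(\sigma,z)\in\Sigma\times\mathcal Y$ of
$$H_{\sigma,z}(A)=\langle A,\sigma\rangle+n^{3/2}\Big(\lambda|\tilde f(\sigma,z)-f_n|-\Lambda\,\Delta(z,A)\Big).$$

*Comparison with $F^\lambda$.* Suppose $A\in\mathcal K$, so that $\bar A=n^{-1/2}A$. Then
$$|z^t-y^t|\le\sqrt{n\Delta}+C\sum_{t'<t}|z^{t'}-y^{t'}|.$$
By induction $|z-y|\le C\sqrt{n\Delta}$, and hence $|\tilde f(\sigma,z)-f(\sigma,A,\xi)|\le C\sqrt\Delta$. Maximizing $C\lambda\sqrt\Delta-\Lambda\Delta$ over $\Delta\ge0$ gives
$$\tilde F\le F^\lambda+C\lambda^2n^{3/2}/\Lambda,$$
with $C$ independent of $\Lambda$. Conversely, rounding $y$ to the grid gives a point $z$ with $\Delta=O(n^{-2})$, so $\tilde F\ge F^\lambda-o(n^{3/2})$ uniformly on $\mathcal K$.

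Outside $\mathcal K$, both $\tilde F$ and $F^\lambda$ are within $O(n^{3/2})$ of $F$, because $f$, $\tilde f$ and $\Delta$ are bounded. Under either entry law, therefore,
$$\limsup_{n\to\infty}n^{-3/2}\,|\mathbb E\tilde F-\mathbb EF^\lambda|\le C\lambda^2/\Lambda.\tag{12}$$

*Replacement of the entries.* Condition on $\xi$. For fixed $z$, the entry $a_e$ appears in only $2m$ summands of $\Delta$. In each, it enters the argument of $\tau_t$ linearly, with a coefficient that is $O(n^{-1/2})$. Hence
$$|\partial_e^jH_{\sigma,z}|\le C_\Lambda\,n^{(1-j)/2},\qquad j=1,2,3.$$
Let $g=\beta^{-1}\log\sum_{\sigma,z}e^{\beta H_{\sigma,z}}$. Then $0\le g-\tilde F\le C\beta^{-1}n\log n$.

Under the probability weights proportional to $e^{\beta H_{\sigma,z}}$, the derivative $\partial_e^3g$ is the sum of three terms: the mean of $\partial_e^3H$, the covariance of $\partial_eH$ and $\partial_e^2H$ multiplied by $3\beta$, and the third central moment of $\partial_eH$ multiplied by $\beta^2$. Thus
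$$|\partial_e^3g|\le C_\Lambda\big(n^{-1}+\beta n^{-1/2}+\beta^2\big).$$
With $\beta=n^{-1/3}$, (F4) shows that the two values of $\mathbb E\tilde F$ differ by at most $C_\Lambda n^{4/3}\log n$. Combine this with (12) and let $\Lambda\to\infty$. ∎

### Proof of Theorem 10

The probe is linear in $\sigma$, and $\sigma^*$ is an average of maximizers. Therefore
$$\lambda n^{3/2}\,|f(\sigma^*,A,\xi)-f_n|\le F^\lambda-F.$$
Given $\eta$, take $\lambda$ from Lemma 8, and apply Lemma 9 to $F^\lambda$ and to $F^0=F$. This gives $\limsup\mathbb E|f(\sigma^*,A,\xi)-f_n|\le2\eta$. Since $\eta$ is arbitrary, the theorem follows. ∎

### Proof of Lemma 11

Let $T$ be a component of $G$, and let $\varepsilon=(p,q)$ be an edge of $T$. Deleting $\varepsilon$ splits $T$ into two trees, which we root at $p$ and $q$. Starting from the leaves, define vectors $u^a\in\mathbb R^n$ by
$$u_i^a=\mathbf 1\{i\in V_a\}\prod_{b\text{ child of }a}w_i^b,\qquad w_i^b=\mathbf 1\{i\in V_a\}\,n^{-1/2}(Au^b)_i .$$
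The sets $V_a$ are disjoint, so colored maps are automatically injective and the sum (6) factors:
$$M_{ij}=\pm n^{-1}u_i^pu_j^q\,Q.$$
The sign depends only on the orientations. If $G=T$, then $Q=1$. Otherwise $Q$ is the signed count of $G\setminus T$, restricted to colored embeddings, and $\mathbb EQ=0$ and $\mathbb EQ^2\le1$. Lemma 6 gives
$$n^{-1}\mathbb E[FP_G]=\pm v^v\,\mathbb E[YQ]+o(1),\qquad Y=n^{-2}(u^p)^\top\sigma^*u^q.\tag{13}$$

*Moments.* Let $b$ be a child of $a$. Given $\xi$, the entries $A_{ij}$ with $i\in V_a$ and $j\in V_b$ are independent of $u^b$. So, conditionally on $\xi$ and $u^b$, the variable $w_i^b$ is sub-Gaussian with variance parameter at most $C|u^b|^2/n$. By induction and Hölder's inequality, each moment of $w_i^b$ and of $u_i^a$ is bounded uniformly in $i$ and $n$. Since $|Y|\le|u^p||u^q|/n$, the same holds for $Y$.

*Approximation.* We claim that, for every vertex $a$ of $T$ and every $\eta>0$, there is a recursion whose last vector $x^{(a)}$ satisfies
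$$\limsup_{n\to\infty}n^{-1}\mathbb E|u^a-x^{(a)}|^2\le\eta^2,\tag{14}$$
both under $\mu$ and for Gaussian entries. We argue by induction from the leaves, with empty products equal to 1.

Take a Lipschitz function $g$ with $0\le g\le\mathbf 1_{J_a}$. Take $\tau$ as in Definition 2, with $|\tau(t)|\le|t|$ everywhere and $\tau(t)=t$ on $[-R,R]$. Put
$$\chi_i=\mathbf 1\{i\in C(a)\}\,g(\xi_i),\qquad \tilde u_i=\chi_i\prod_{b\text{ child of }a}\tau\big(n^{-1/2}(Au^b)_i\big).$$
Then $|\tilde u_i|\le|u_i^a|$. Moreover $\tilde u_i=u_i^a$ unless $g(\xi_i)\ne\mathbf 1_{J_a}(\xi_i)$ or $|w_i^b|>R$ for some child $b$. By the moment bounds and Cauchy–Schwarz, we can fix $g$, $R$ and $\tau$ so that $n^{-1}\mathbb E|u^a-\tilde u|^2\le\eta^2/4$ under both laws.

Now run recursions for the children of $a$ one after another, applying $\tau$ at the last step of each. Then append the vector
$$x_i^{(a)}=\chi_i\prod_{b\text{ child of }a}\tau\big((\bar Ax^{(b)})_i\big).$$
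This step has the form (7), because all factors have bounded range. For $A\in\mathcal K$,
$$|\tilde u-x^{(a)}|\le C\sum_b|u^b-x^{(b)}|,$$
while $|\tilde u-x^{(a)}|\le C\sqrt n$ always. Here $C$ depends only on $\tau$, $\omega$ and $T$. Choosing the recursions for the children accurately enough proves (14).

*Conclusion.* Concatenate the recursions for $p$ and $q$, and repeat their last steps at the end. This gives the probe $f=n^{-2}(x^{(p)})^\top\sigma x^{(q)}$. Since $\|\sigma^*\|\le n$, (14) implies, for $\eta\le1$, that
$$\limsup_{n\to\infty}\mathbb E|Y-f(\sigma^*,A,\xi)|\le C\eta,$$
with $C$ independent of $\eta$. By Theorem 10, $\limsup\mathbb E|Y-f_n|\le C\eta$ under both laws, with the same sequence $f_n$.

Letting $\eta\to0$ shows that $\mathbb E|Y-\mathbb EY|\to0$, and that the values of $\mathbb EY$ under the two laws differ by $o(1)$. By (13), the latter proves the claim for trees. As $Y$ has bounded fourth moments, we also have $\operatorname{Var}(Y)\to0$. If $G\ne T$, then $|\mathbb E[YQ]|\le\operatorname{Var}(Y)^{1/2}\to0$, and so $\theta_G\to0$. ∎

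### Proof of Lemma 12

Let $T_1,\dots,T_m$ be trees, possibly with repetitions, with $\bar v$ vertices in total. The moment $\mathbb E\prod_lP_{T_l}$ is $n^{-\bar v/2}$ times a sum of bounded terms indexed by embeddings $(\iota_1,\dots,\iota_m)$. A term vanishes unless each edge that is used, and hence each index that is used, lies in at least two images. Terms in which some index lies in three or more images use at most $(\bar v-1)/2$ indices, and together contribute $O(n^{-1/2})$.

In the remaining terms, each index that is used lies in exactly two images. If $i$ lies in images $l$ and $l'$, then every edge at $i$ in either image belongs to both. As trees are connected, the two images coincide. The embeddings therefore form pairs with equal images, and different pairs are vertex-disjoint. The expectation factors over the pairs, and dropping the disjointness constraint from the resulting sum changes it by $O(1/n)$. Thus
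$$\mathbb E\prod_lP_{T_l}=\sum_{\text{pairings}}\ \prod_{\{l,l'\}}\mathbb E[P_{T_l}P_{T_{l'}}]+o(1).$$
After normalization, these are the moments of independent standard Gaussians. The lemma follows by the method of moments. ∎

### Proof of Theorem 2

A pattern that is not a tree either contains a cycle or is a disconnected forest. Since $\mathcal G_k$ is finite, (4) follows from Lemmas 5, 7 and 11.

Let $\nu_{n,k}=\sum_{T\in\mathcal T_k}\theta_T^2$. By (4) and orthogonality,
$$0\le\nu_n-\nu_{n,k}\le(2k+2)^{-1}+o(1).\tag{15}$$
The convergence in Lemma 12 holds in $W_2$, and the coefficients $\theta_T$ are bounded. Hence the $W_2$ distance between $\sum_{T\in\mathcal T_k}\theta_TZ_T$ and $\mathcal N(0,\nu_{n,k})$ tends to 0. By (4), (15) and the triangle inequality, the limit superior of the distance in (5) is at most $2(2k+2)^{-1/2}$. Letting $k\to\infty$ proves (5).

Universality of $\theta_T$ is part of Lemma 11. Universality of $\nu_n$ then follows from (15). ∎

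### Proof of Proposition 3

*Part 1.* Every $\sigma\in\Sigma$ has the same sum of entries. By Lemma 5,
$$\mathbb E\Big[F\sum_ea_e\Big]=\sum_e\mathbb ED_e=\sum_{i<j}B_{ij}+o(n^2).$$
Cauchy–Schwarz gives $N\operatorname{Var}(F)\ge(c^2-o(1))n^4$.

*Part 2.* By Theorem 2, we may take $\mu$ Gaussian. Let $n'=n-1-\kappa$. The map $(Ux)_{ij}=(x_i+\kappa x_j)/\sqrt{n'}$, $i\ne j$, is an isometry from $\{x:\sum_ix_i=0\}$ into $\mathcal M$. It satisfies $\langle Ux,X\rangle=x^\top X\mathbf 1/\sqrt{n'}$.

Let $A^\circ$ be the component of $A$ orthogonal to the range of $U$. We may write $A=A^\circ+U(z-\bar z\mathbf 1)$, where $z$ is a standard Gaussian vector independent of $A^\circ$, and $\bar z$ is the average of its coordinates. The row sums $s=A\mathbf 1$ satisfy $s-\bar s\mathbf 1=\sqrt{n'}(z-\bar z\mathbf 1)$, and
$$\langle A,\sigma\rangle=\langle A^\circ,\sigma\rangle+\ell(\sigma),\qquad \ell(\sigma)=(z-\bar z\mathbf 1)^\top\sigma\mathbf 1/\sqrt{n'}.$$
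Let $\sigma^\circ\in\Sigma$ maximize $\langle A^\circ,\sigma\rangle$, and put $m^\circ=\mathbb E\langle A^\circ,\sigma^\circ\rangle$. By Jensen's inequality and the hypothesis, $m^\circ\le\mathbb EF\le C_0n^{3/2}$ for some $C_0$. Also,
$$\mathbb EF\le m^\circ+\mathbb E\ell(\sigma^*).\tag{16}$$

We now construct a competitor for $\sigma^*$. The vector $\rho=\sigma^\circ\mathbf 1$ is a rearrangement of $r$. Pair the indices of its $\lfloor n/2\rfloor$ largest coordinates with those of its $\lfloor n/2\rfloor$ smallest, using only $A^\circ$. This gives disjoint pairs $(i,j)$ with $\rho_i\ge\rho_j$ and
$$\sum_{(i,j)}(\rho_i-\rho_j)=\min_t\sum_i|r_i-t|\ge cn^2.$$
Put $t_0=(8C_0+1)/c$. Let $\sigma'$ be obtained from $\sigma^\circ$ by transposing each pair for which $z_j-z_i>t_0$. Given $A^\circ$, these transpositions occur independently, with a probability $p_0>0$ that does not depend on $n$. Each one increases $\ell$ by $(z_j-z_i)(\rho_i-\rho_j)/\sqrt{n'}$. Since $\mathbb E\ell(\sigma^\circ)=0$ and $n'\le n$,
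$$\mathbb E\ell(\sigma')\ge c\,t_0\,p_0\,n^{3/2}.$$

To bound the loss in the other term, let $g(p)$ be the expected value of $\langle A^\circ,\sigma\rangle$ when $\sigma$ is obtained from $\sigma^\circ$ by transposing the pairs independently with probability $p\in[0,1]$. Each entry of $\sigma$ depends on at most two transpositions, so $g$ is a polynomial of degree at most two. We have $g(0)=m^\circ$. Since $A^\circ$ and $-A^\circ$ have the same law, $|g|\le m^\circ$ on $[0,1]$.

The identity $g'(0)=-3g(0)+4g(1/2)-g(1)$, its analogue at 1, and the linearity of $g'$ give $|g'|\le8m^\circ$ on $[0,1]$. Therefore
$$\mathbb EF\ge g(p_0)+\mathbb E\ell(\sigma')\ge m^\circ+(ct_0-8C_0)\,p_0n^{3/2}=m^\circ+p_0n^{3/2}.$$
Comparing with (16) yields $\mathbb E\ell(\sigma^*)\ge p_0n^{3/2}$.

Finally, by Lemma 5,
$$\mathbb E[FP_{S_2}]=n^{-3/2}\,\mathbb E\sum_{i\ne j}D_{ij}(s_i-A_{ij})=n^{-3/2}\,\mathbb E\big[s^\top\sigma^*\mathbf 1-2F\big]+o(n).$$
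The number $\mathbf 1^\top\sigma^*\mathbf 1$ is deterministic and $\mathbb E\bar s=0$, so $\mathbb E[s^\top\sigma^*\mathbf 1]=n'\,\mathbb E\ell(\sigma^*)$. Thus $\mathbb E[FP_{S_2}]\ge(p_0-o(1))n$. Since $\mathbb EP_{S_2}^2\to2$ and $\nu_n\ge\theta_{S_2}^2$, both claims follow.

*Part 3.* For a tree $T$, apply (13) with $q$ a leaf, reversing the orientation of $\varepsilon$ if necessary. Then $u^q$ is the indicator of $V_q$. Its coordinates are i.i.d. and independent of $\sigma^*$, so
$$\mathbb E|\sigma^*u^q|^2\le\mathbb E|\sigma^*\mathbf 1|^2+n^2\le|r|^2+n^2=o(n^3).$$
Since $\mathbb E|u^p|^2\le Cn$, we obtain $\mathbb E|Y|\to0$. Hence every $\theta_T$ tends to 0, and (15) gives $\nu_n\to0$. ∎

### Proof of Corollary 4

Take $\kappa=+1$. For the submatrix problem, use two classes of size $n$, one for rows and one for columns. Let $B$ be the adjacency matrix of a complete bipartite graph between $k_1$ rows and $k_2$ columns.

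For the other two problems, use one class and write the edge indicators as $p+\sqrt{p(1-p)}\,A_{ij}$. The constant $p$ contributes the same amount for every permutation. Take $B$ to be the adjacency matrix of a $k$-clique in the second problem, and $B_{ij}=-|i-j|/n$ in the third.

In each case the statistic is an affine function of $F$, and Part 1 of Proposition 3 applies. The claim follows from (5). ∎

### Proof of Theorem 1

Take one class, $\kappa=-1$, $\mu$ uniform on $\{\pm1\}$, and $B_{ij}=\operatorname{sign}(j-i)$. Then $F=N-2I_n$ by (1), so $\operatorname{Var}(I_n)\le N/4$.

*Non-degeneracy.* The row sums $r_i=n+1-2i$ satisfy $\min_t\sum_i|r_i-t|=\lfloor n^2/2\rfloor$. We check that $\mathbb EF=O(n^{3/2})$ for Gaussian entries by a dyadic argument like that of Fernandez de la Vega (1983).

Write the ranks $0,\dots,n-1$ with $d=\lceil\log_2n\rceil$ binary digits. Decompose $B=\sum_{t=1}^dB_t$, where $B_t$ retains the pairs of ranks that first differ in digit $t$ from the left. Each rank lies in at most $2^{d-t}$ such pairs, so $|B_t|^2\le n^22^{-t}$. The matrix $B_t^\pi$ is determined by the first $t$ digits of each player's rank, so it takes at most $2^{tn}$ values. By (F1),
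$$\mathbb EF\le C\sum_{t\ge1}n2^{-t/2}\sqrt{tn}=O(n^{3/2}).$$

Part 2 of Proposition 3 now gives $\liminf\theta_{S_2}>0$ and the lower bound on the variance. The central limit theorem follows from (5). Joint normality of subsequential limits follows from (3), (4) and Lemma 12. The correlation of $I_n$ and $K_n$ equals $\theta_{S_2}/\sqrt{\nu_n}$, which is bounded below by a positive constant for large $n$.

*The correlation stays away from 1.* Let $e_{ij}^{(d)}$ be the sum of $A_{ij_1}\cdots A_{ij_d}$ over ordered tuples of distinct indices outside $\{i,j\}$. Since the entries are $\pm1$,
$$(s_i-A_{ij})\,e_{ij}^{(d)}=e_{ij}^{(d+1)}+d(n-1-d)\,e_{ij}^{(d-1)}.$$
Comparing this with the recurrence for the Hermite polynomials $\mathrm{He}_d$ shows that $n^{-d/2}e_{ij}^{(d)}-\mathrm{He}_d(s_i/\sqrt n)\to0$ in $L^2$. By Lemma 5 and symmetry, for $d\ge1$,
$$\frac{\mathbb E[FP_{S_{d+1}}]}n=n^{-2}\sum_{i\ne j}\mathbb E\big[D_{ij}\,n^{-d/2}e_{ij}^{(d)}\big]=\mathbb E\big[\varrho_n\,\mathrm{He}_d(\zeta_n)\big]+o(1),\tag{17}$$
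where $\varrho_n=(\sigma^*\mathbf 1)_1/n\in[-1,1]$ and $\zeta_n=s_1/\sqrt n$.

Suppose that the correlation tends to 1 along a subsequence. Bessel's inequality then forces $\theta_{S_{d+1}}\to0$ for every $d\ge2$. Pass to a further subsequence along which $(\varrho_n,\zeta_n)$ converges in law to $(\varrho,\zeta)$, where $\zeta$ is standard normal. The moments of $\zeta_n$ are bounded, so we may take limits in (17). It follows that $\mathbb E[\varrho\mid\zeta]$ is orthogonal to $\mathrm{He}_d(\zeta)$ for all $d\ge2$, and is therefore an affine function of $\zeta$. Being bounded, it is constant. Then (17) with $d=1$ gives $\theta_{S_2}\to0$ along the subsequence, contradicting $\liminf\theta_{S_2}>0$. ∎
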